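\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ci}{\mathbb C_\infty}
\newcommand{\oK}{\overline K}
\newcommand{\bA}{\mathbf A}
\newcommand{\bk}{\mathbf k}
\newcommand{\bT}{\mathbb T}
\newcommand{\bO}{\mathbb O}
\newcommand{\bL}{\mathbb L}
\newcommand{\bG}{\mathbb G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
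\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Mat}{Mat}

\title{Zagier-Hoffman's conjectures for Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J93; Secondary 11G09, 11M32, 11M38}
\keywords{Drinfeld modules, multiple polylogarithms, Taelman units, Anderson-Brownawell-Papanikolas criterion}

\begin{document}

\begin{abstract}
The Zagier-Hoffman theorems in positive characteristic concern periods built from the Carlitz module. We prove a dimension formula of Zagier's type for every Drinfeld $\Fq[t]$-module without extra endomorphisms, of any rank and over any global function field. It gives, in every weight, the exact dimension of the space of periods obtained by iterating integral points of the twisted symmetric powers of the module, subject to a splitting condition at infinity. The answer depends only on the rank, the degree of the field and the Galois action on the period lattices. For modules with constant coefficients we also prove analogues of Brown's theorem and of Hoffman's conjecture, in terms of explicit convergent series.
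\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Classical setting}

Zagier's conjecture predicts that the dimensions of the spaces of real multiple zeta values (MZV's) have the generating series
\begin{equation}\label{eq:zagier}
\frac1{1-X^2-X^3}=\frac1{1-X^2}\cdot\frac1{1-X^3-X^5-X^7-\cdots},
\end{equation}
and Hoffman's conjecture proposes a basis. The right-hand side explains where the formula comes from. Its first factor counts the powers of $2\pi i$ that are real. Its second factor counts words in an alphabet whose letters are the integral extensions of $\mathbb Q(0)$ by the $\mathbb Q(s)$. Deligne and Goncharov \cite{DG05} obtained upper bounds of this shape from the theory of mixed Tate motives over rings of integers, and Brown \cite{Bro12} showed that MZV's account for all the periods over $\mathbb Z$. Complete systems of motivic relations are now known \cite{Ope26,Hir26}, but the equality in Zagier's conjecture is open.

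The same question arises when $2\pi i$ is replaced by the periods of an elliptic curve, and the Tate motives by its twisted symmetric powers \cite{Gon98}. In that case even the size of the alphabet is conjectural.

\subsection{Function field setting}

\subsubsection{Earlier work}
Let $A=\Fq[\theta]$, $K=\Fq(\theta)$ and $K_\infty=\Fq((1/\theta))$. Let $\Ci$ be the completion of an algebraic closure of $K_\infty$, and let $\oK$ be the algebraic closure of $K$ in $\Ci$. For a second variable $t$ we put $\bA=\Fq[t]$ and $\bk=\Fq(t)$.

The analogues of Zagier's and Hoffman's conjectures for Thakur's MZV's \cite{Tha04} were proved by Im, Kim, Le, Ngo Dac and Pham \cite{IKLNP}, who also treated alternating MZV's, and independently by Chang, Chen and Mishiba \cite{CCM23}. Chang \cite{Cha14} had shown that there are no relations between different weights. More recently the $\Fq$-linear relations \cite{HHLL26} and the algebra structure \cite{Lai26} have been determined. All of this concerns the Carlitz module, which plays the role of the Tate motive.

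Drinfeld modules of higher rank play the role of elliptic curves. Chang and Papanikolas \cite{CP12} found all algebraic relations between their periods, quasi-periods and logarithms, and Gezmi\c s and Namoijam \cite{GN} studied logarithms of their Carlitz twists. These are results in depth one. The aim of this paper is to obtain the analogue of \eqref{eq:zagier} in all depths and all ranks.

\subsubsection{The periods attached to a Drinfeld module}\label{sec:setup}
Let $L\subset\oK$ be a finite extension of $K$ of degree $n$, and let $O$ be the integral closure of $A$ in $L$. Let $\phi$ be a Drinfeld module of rank $r\geq1$ given by
\[
\phi_t=\theta+g_1\tau+\dots+g_r\tau^r,\qquad g_i\in O,\quad g_r\neq0 .
\]
Every Drinfeld module over $L$ has such a model, and we make no assumption on its reduction. For each place $v\mid\infty$ of $L$ we embed $L_v$ in $\Ci$ over $K_\infty$. We denote by $\bT_v$ the Tate algebra in $t$ over $L_v$ and by $\Lambda_v\subset L_v^{\rm sep}$ the period lattice. The place given by $L\subset\Ci$ is called $v_0$. Put
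\[
\cP=O[t][x_0,\dots,x_{r-1},z]\ \subset\ \cT=\prod_{v\mid\infty}\bT_v[x_0,\dots,x_{r-1},z].
\]
We give each $x_j$ the weight $(1,0)$ and $z$ the weight $(0,1)$. A subscript $w$ denotes the part of weight $w$. We let $\tau$ be the ring endomorphism of $\cT$ which raises the coefficients of the series in $t$ to the $q$-th power and satisfies
\begin{equation}\label{eq:tau}
\tau x_0=\frac{g_1x_0+x_1}{t-\theta^q},\qquad
\tau x_j=g_{j+1}x_0+x_{j+1}\quad(0<j<r),\qquad
\tau z=\frac{(-1)^{r-1}g_r\,z}{t-\theta^q},
\end{equation}
where $x_r=0$. Thus the $x_j$ form a basis of the dual $t$-motive of $\phi$, and $z$ is a basis of its determinant. The weight $(a,b)$ corresponds to $\Sym^a\phi\otimes(\det\phi)^{\otimes b}$. \emph{If $r=1$, then $\det\phi=\phi$, so we omit $z$, take $b=0$, and put $Y=0$ in the series below.}

We write $\ev$ for the evaluation of the $v_0$-component at
\[
t=\theta,\qquad (x_0,\dots,x_{r-1})=(1,0,\dots,0),\qquad z=1 .
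\]
Given $k=(k_1,\dots,k_N)$ with $k_i\in\mathbb Z^2$ and a ring $\mathcal R$ graded by weights, let $\bG_k(\mathcal R)$ be the group of $N\times N$ matrices whose $(i,j)$ entry lies in $\mathcal R_{k_j-k_i}$ and equals $\delta_{ij}$ when $k_i=k_j$.

\begin{definition}
A \emph{unit} is a matrix $F\in\bG_k(\cT)$, for some $k$, such that $\tau(F)^{-1}F\in\bG_k(\cP)$. The number $\ev F_{ij}\in L_{v_0}$ is a \emph{period of weight} $k_j-k_i$. We denote by $\cZ_w(\phi)$ the $K$-span of the periods of weight $w$.
\end{definition}

The evaluation makes sense by Lemma \ref{lem:conv}. The matrix $\tau(F)^{-1}F$ describes an iterated extension defined over $O$, and $F$ trivializes it over the completions at infinity. So $\cZ_w(\phi)$ is an analogue of the space of real periods of mixed Tate motives over a ring of integers. In weight $(1,0)$ the periods come from the logarithms $u\in\prod_vL_v$ with $\exp_\phi(u)\in O$, which are Taelman's units \cite{Tae10}.

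\subsection{Main results}

\subsubsection{Statements of the main results}
Put
\begin{align*}
H_v(X,Y)&=\sum_{a,b}\rank_A\Big(\Sym^a\Lambda_v\otimes({\textstyle\bigwedge^r}\Lambda_v)^{\otimes b}\Big)^{\mathrm{Gal}(L_v^{\rm sep}/L_v)}X^aY^b,\\
e(X,Y)&=\frac1{(1-X)^r(1-Y)}\Big(\frac X{1-X}+\frac Y{1-Y}\Big).
\end{align*}
The series $H_v$ is rational, since it is the Hilbert series of the invariants of a finite group.

\begin{theoremx}\label{thm:A}
Suppose that $\End_{\oK}(\phi)=\bA$. Then
\[
\sum_{a,b}\dim_K\cZ_{a,b}(\phi)\,X^aY^b
=\frac{H_{v_0}(X,Y)}{1-n\,e(X,Y)+\sum_{v\mid\infty}\big(H_v(X,Y)-1\big)} .
\]
Moreover $\cZ_w(\phi)\cZ_{w'}(\phi)\subset\cZ_{w+w'}(\phi)$, and the natural map $\oK\otimes_K\bigoplus_w\cZ_w(\phi)\to\Ci$ is injective.
\end{theoremx}

For $L=K$ the series is $H/(H-e)$. For example, let $q=2$ and $\phi_t=\theta+\tau+\tau^2$. Theorem \ref{thm:B} below gives $H(X,0)=1/((1-X^2)(1-X^3))$, so that
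\[
\sum_a\dim_K\cZ_{a,0}(\phi)X^a=\frac{1-X}{1-2X-2X^2-2X^3-X^4}=1+X+4X^2+12X^3+35X^4+\cdots.
\]

We now turn to explicit series. For homogeneous $P_1,\dots,P_m\in\oK[t][x,z]$ of non-zero weights, put
\begin{equation}\label{eq:Li}
\Li_\phi(P_1,\dots,P_m)=\sum_{d_1>\dots>d_m\geq0}\ev(\tau^{d_1}P_1)\cdots\ev(\tau^{d_m}P_m),
\end{equation}
with the value $1$ for $m=0$. The series converges when the $P_i$ are \emph{small} in the sense of \S\ref{sec:small}. Write $\log_\phi=\sum_d\beta_d\tau^d$. By \eqref{eq:tau}, the numbers $\ev(\tau^dx_0)$ satisfy the recursion $(\theta-\theta^{q^d})\beta_d=\sum_{i\geq1}g_i^{q^{d-i}}\beta_{d-i}$, so they are the $\beta_d$. Hence
\[
\Li_\phi(\xi_1x_0^{s_1},\dots,\xi_mx_0^{s_m})=\sum_{d_1>\dots>d_m\geq0}\beta_{d_1}^{s_1}\cdots\beta_{d_m}^{s_m}\,\xi_1^{q^{d_1}}\cdots\xi_m^{q^{d_m}} .
\]
For the Carlitz module these are the multiple polylogarithms of \cite{Cha14}, on which \cite{IKLNP} is based.

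\begin{theoremx}\label{thm:B}
Let $L=\mathbb F_{q^n}(\theta)$. Suppose that all $g_i$ lie in $\Fq$ and that the indices $i$ with $g_i\neq0$ have greatest common divisor $1$. Then $\End_{\oK}(\phi)=\bA$. Write $H_{v_0}=\sum h_{a,b}X^aY^b$, and let $\cM$ be the set of monomials
\[
\varepsilon\,\theta^jx_0^{a_0}\cdots x_{r-1}^{a_{r-1}}z^b,\qquad 0\leq j<a_0+b,
\]
where $\varepsilon$ runs through a fixed $\Fq$-basis of $\mathbb F_{q^n}$.
\begin{enumerate}
\item The space $\cZ_w(\phi)$ is spanned by the series $\Li_\phi(P_1,\dots,P_m)$ of total weight $w$ with all $P_i\in\cM$.
\item One can remove $h_w$ monomials of each weight $w\neq0$ from $\cM$ so that the remaining set $\cM'$ has the following property. The products $\eta\cdot\Li_\phi(P_1,\dots,P_m)$ with $m\geq0$ and $P_i\in\cM'$ form a basis of $\bigoplus_w\cZ_w(\phi)$, where $\eta$ runs through a homogeneous basis of the Galois invariant polynomials over $K$ in the periods of $\phi$ and $\det\phi$.
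\item Consider the tuples $(a_0,\dots,a_{r-1})$ of non-negative integers with sum $a$ such that $q^r-1$ divides $\sum_i(a_i+b)q^i$. The number $h_{a,b}$ is a sum over their orbits under cyclic rotation, and an orbit of length $m$ contributes
\[
\dim_{\Fq}\{c\in\mathbb F_{q^n}:\ c^{q^m}=(-1)^{(r-1)bm}c\}.
\]
\end{enumerate}
\end{theoremx}

Our last result allows arbitrary algebraic arguments. It says that linear independence in depth one implies linear independence in every depth. The $\bA$-module $E_w(\oK)$ which appears in it is defined in \S\ref{sec:E}; for $w=(1,0)$ it is $\phi(\oK)$.

\begin{theoremx}\label{thm:C}
Suppose that $\End_{\oK}(\phi)=\bA$. Let $(P_i)_{i\in I}$ be small homogeneous elements of $\oK[t][x,z]$ of non-zero weights. The following are equivalent.
\begin{enumerate}
\item For each $w$, the $P_i$ of weight $w$ are $\bA$-linearly independent in $E_w(\oK)$.
\item The numbers $\Li_\phi(P_{i_1},\dots,P_{i_m})$, for all $m\geq0$ and $i_1,\dots,i_m\in I$, are linearly independent over the field generated over $\oK$ by the periods and quasi-periods of $\phi$.
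\end{enumerate}
\end{theoremx}

\subsubsection{Ingredients of the proofs}
The upper bound starts from a unit theorem in each weight. Its proof adapts Taelman's argument \cite{Tae10}; see \cite{Fan15} for $t$-modules and \cite{Gaz24,GM} for the point of view of motivic cohomology. The rank in the unit theorem gives the size of the alphabet. The finiteness of the class module shows that there is no obstruction to extending units to higher depth. We can therefore build one unit from which all the others are obtained, as one builds a versal deformation.

For the lower bound we use the Anderson-Brownawell-Papanikolas criterion \cite{ABP04} and the theorem of Chang and Papanikolas on periods. In \cite{IKLNP,CCM23} the criterion leads to a system of Frobenius difference equations that has to be solved. Here we solve no such system. Instead we attach a symbol to the deepest part of a relation. This is a difference version of the standard argument for the independence of iterated integrals \cite{Che77,DDMS11}. Two further points are needed: the letters remain independent over the field generated by the rigid analytic trivialization of $\phi$, and the symbols remain independent after evaluation.

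\subsubsection{Plan of the paper}
In \S\ref{sec:alg} we construct generators of $\cZ_w(\phi)$. In \S\ref{sec:trans} we prove the independence theorem and deduce Theorem \ref{thm:A}. In \S\ref{sec:app} we prove Theorems \ref{thm:C} and \ref{thm:B}.

\subsection{Remark}
Nothing is proved here about the classical conjectures. We do not treat modules with extra endomorphisms, nor the quasi-periods obtained by evaluating units at other values of $x$. For the Carlitz module over $K$, the space $\cZ_w$ contains Thakur's MZV's of weight $w$ but is in general larger than their span. Thus Theorem \ref{thm:A} does not give back the dimensions found in \cite{IKLNP,CCM23}.


\section{A unit theorem and a set of generators}\label{sec:alg}

No assumption on $\End(\phi)$ is needed in this section. We put $\Delta=1-\tau$.

\subsection{Coordinates at an infinite place}\label{sec:coord}

Let $\bT$ be the Tate algebra over $\Ci$, with Gauss norm $\|\cdot\|$, and write $f^{(i)}$ for the $i$-fold twist of $f$. Let $\bO\subset\bT$ be the ring of series which converge for $|t|\leq|\theta|$. Fix $v\mid\infty$. The formulas \eqref{eq:tau} define an automorphism $\tau$ of $\bT[x,z]$, and we put $\sigma=\tau^{-1}$. If $x$ denotes the column vector $(x_j)$, then
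\[
\sigma x=\Phi x,\qquad \sigma z=(\det\Phi)z,\qquad \Phi=C\cdot\mathrm{diag}(t-\theta,1,\dots,1),
\]
for some $C\in\GL_r(\oK)$.

We recall some facts on the Anderson generating functions
\[
f_\omega=\sum_{m\geq0}\exp_\phi(\omega/\theta^{m+1})\,t^m\in\bT,\qquad\omega\in\Lambda_v;
\]
see \cite[\S4.2]{Pel08} and \cite[\S3.4]{CP12}. They satisfy $f_{\theta\omega}=tf_\omega$ and $(t-\theta)f_\omega=\sum_{i\geq1}g_if_\omega^{(i)}$. The function $f_\omega$ is meromorphic on $\Ci$, its poles are simple and lie among $\theta,\theta^q,\dots$, and its residue at $\theta$ is $-\omega$. If $\omega_1,\dots,\omega_r$ is a basis of $\Lambda_v$, then $(f_{\omega_i}^{(j)})_{1\leq i\leq r,\,0\leq j<r}$ lies in $\GL_r(\bT)$.

Define $y_1,\dots,y_r$, the matrix $\Upsilon$ and $y_0$ by
\[
y_i=(t-\theta)f_{\omega_i}x_0+\sum_{0<j<r}f_{\omega_i}^{(j)}x_j,\qquad (y_1,\dots,y_r)^{\mathsf T}=\Upsilon x,\qquad y_0=(\det\Upsilon)z .
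\]
For $r=1$ we omit $y_0$. By \eqref{eq:tau} all the $y_i$ are fixed by $\tau$. The matrix $\Upsilon$ has entries in $\bO$. Its inverse $\Psi$ satisfies $\Psi^{(-1)}=\Phi\Psi$, so it has entire entries \cite[Proposition 3.1.3]{ABP04}. Therefore
\[
\bT[x,z]=\bT[y],\qquad \bO[x,z]=\bO[y],
\]
and \emph{in the variables $y$, the map $\tau$ acts by twisting the coefficients.} For $v=v_0$, the matrix $\Upsilon(\theta)$ is the matrix of periods and quasi-periods of $\phi$, up to the sign of its first column. We have $\ev y_i=-\omega_i$ for $i\geq1$, and $\ev y_0=\det\Upsilon(\theta)$ is a period of $\det\phi$.

The kernel of $\Delta$ on $\bT[x,z]$ is $\bA[y]$. The series $f_\omega$ has coefficients in the finite Galois extension $L_v(\Lambda_v)$, and $\omega\mapsto f_\omega$ is Galois equivariant. Hence the kernel $\cH_v$ of $\Delta$ on $\bT_v[x,z]$ is the ring of Galois invariants in $\bA[y]$, and its Hilbert series is $H_v$. We put $\cH=\prod_v\cH_v\subset\cT$.

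\begin{lemma}\label{lem:conv}
If $F\in\bT[x,z]$ and $\Delta F\in\bO[x,z]$, then $F\in\bO[x,z]$. In particular $\ev$ is defined on the entries of a unit.
\end{lemma}

\begin{proof}
We work in the variables $y$. If $\sum c_mt^m\in\bT$, then $|c_m-c_m^q|=|c_m|$ for large $m$. This proves the first assertion. The second follows by induction on the weight from $F=\tau(F)P$ with $P\in\bG_k(\cP)$, because $\tau$ preserves $\bO[y]$.
\end{proof}

\subsection{The modules $E_w$}\label{sec:E}

For a monomial $\mu=x_0^{a_0}\cdots x_{r-1}^{a_{r-1}}z^b$ put $o(\mu)=a_0+b$. Let $e_w$ be the sum of $o(\mu)$ over the monomials of weight $w$. Then $\sum e_{a,b}X^aY^b=e(X,Y)$. For a commutative $O$-algebra $R$ we put
\[
\cP(R)=R[t][x,z],\qquad
\cQ(R)=\bigoplus_\mu R[t]\,(t-\theta)^{o(\mu)}\mu,\qquad
\cC(R)=\bigoplus_\mu\bigoplus_{j<o(\mu)}R\,t^j\mu,
\]
and $\cQ=\cQ(O)$. The subring $\cQ(R)$ is generated over $R[t]$ by $(t-\theta)x_0$, $x_1,\dots,x_{r-1}$ and $(t-\theta)z$. By \eqref{eq:tau} we have a ring homomorphism $\tau:\cQ(R)\to\cP(R)$. We note that
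\begin{equation}\label{eq:Q}
\sigma\big(\cP(\oK)\big)=\cQ(\oK),\qquad \ev\big(\cQ_w(\oK)\big)=0\quad\text{for }w\neq0 .
\end{equation}
For $w\neq0$ we define the $\bA$-module
\[
E_w(R)=\cP_w(R)/\Delta\cQ_w(R).
\]
Compare the tensor products of Drinfeld modules in \cite{Ham93}.

\begin{lemma}\label{lem:normal}
For $w\neq0$, the map $\cC_w(R)\oplus\cQ_w(R)\to\cP_w(R)$ given by $(c,Q)\mapsto c+\Delta Q$ is bijective. In particular $E_w(O)\to E_w(\oK)$ is injective.
\end{lemma}

\begin{proof}
Give $t$ the degree $r$, give $x_j$ the degree $r-j$ for $0<j<r$, and give $x_0$, $z$ and the elements of $R$ the degree $0$. Let $\alpha\in R$ and $Q=\alpha t^i(t-\theta)^{o(\mu)}\mu$. Then $Q$ is $\alpha t^{i+o(\mu)}\mu$ plus terms of lower degree. The map $\tau$ lowers the degree of each of the above generators of $\cQ(R)$, so $\tau Q$ also consists of terms of lower degree. Thus our additive map respects the filtrations by degree and is bijective on the graded pieces.
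\end{proof}

For $w=(1,0)$ the lemma identifies $E_w(R)$ with $R$ through $\xi\mapsto\xi x_0$. Modulo $\Delta\cQ(R)$ we have
\[
t\xi x_0\equiv\theta\xi x_0+\xi^q(g_1x_0+x_1)\equiv\dots\equiv\phi_t(\xi)x_0 ,
\]
so that $E_{1,0}(R)=\phi(R)$.

\subsection{The unit theorem}

\begin{proposition}\label{prop:unit}
Let $w\neq0$. The group $\cT_w/(\cP_w+\Delta\cT_w)$ is finite, and
\[
U_w=\{F\in\cT_w:\ \Delta F\in\cP_w\}/\cQ_w
\]
is a finitely generated $\bA$-module of rank $ne_w$.
\end{proposition}

\begin{proof}
Put $L_\infty=\prod_vL_v$, in which $O$ is discrete and cocompact. Equip $\cT_w$ with the maximum of the Gauss norms of the coefficients of the monomials $\mu$. There is a constant $c$ with $\|\tau F\|\leq c\|F\|^q$. Hence, for a sufficiently small ball $B\subset\cT_w$ around $0$, the map $\Delta:B\to B$ is bijective and $B\cap\cP_w=0$. The ball $B$ is an $\bA$-module. Put
\[
N_0=\cT_w/(\cQ_w+B),\qquad N_1=\cT_w/(\cP_w+B).
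\]
We have $\cT_w=\cP_w(L_\infty)+B$, and the quotient of $L_\infty/O$ by an open subgroup is finite. So $N_1$ is finitely generated over $\bA$. The kernel of the projection $N_0\to N_1$ is $\cP_w/\cQ_w=\bigoplus_\mu O[t]/(t-\theta)^{o(\mu)}$, which is free of rank $ne_w$ over $\bA$. Thus $N_0$ is finitely generated and $\rank N_0-\rank N_1=ne_w$.

By the choice of $B$, the map $\Delta:N_0\to N_1$ has kernel $U_w$ and cokernel $\cT_w/(\cP_w+\Delta\cT_w)$. By Lemma \ref{lem:normal} with $R=L_\infty$, the group $\cC_w(L_\infty)=L_\infty^{e_w}$ maps onto this cokernel. The kernel of that map contains $O^{e_w}$ and an open subgroup. So the cokernel is finite, and $\rank U_w=ne_w$.
\end{proof}

Lemma \ref{lem:normal} gives $\cH_w\cap\cQ_w=0$. Hence $\cH_w$ embeds in $U_w$, and the numbers $\ell_w=\rank(U_w/\cH_w)$ satisfy
\begin{equation}\label{eq:ell}
\sum_{(a,b)\neq0}\ell_{a,b}X^aY^b=n\,e(X,Y)-\sum_{v\mid\infty}\big(H_v(X,Y)-1\big).
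\end{equation}

\subsection{A set of generators}\label{sec:gen}

A subscript $\bk$ denotes the tensor product with $\bk$ over $\bA$. Elements of $\bk$ have no pole at $t=\theta$, so $\ev$ extends to $\bO[x,z]_\bk$. If we allow units with $F\in\bG_k(\cT_\bk)$ and $\tau(F)^{-1}F\in\bG_k(\cP_\bk)$, the spaces $\cZ_w(\phi)$ do not change. Indeed, we can clear denominators by multiplying the entries of weight $(a,b)$ by $c^{a+b}$ for a suitable non-zero $c\in\bA$.

For each $w\neq0$ choose $\ell_w$ elements $F_i\in\cT_w$ which represent a basis of $(U_w/\cH_w)_\bk$, and put $P_i=\Delta F_i\in\cP_w$. Let $I$ be the set of all these indices $i$. If $\sum c_iP_i=\Delta Q$ with $c_i\in\bA$ and $Q\in\cQ_w$, then $\sum c_iF_i-Q\in\cH_w$, so all $c_i$ vanish. Together with Lemma \ref{lem:normal}, this shows that
\begin{equation}\label{eq:indep}
\text{the $P_i$ of weight $w$ are $\bA$-linearly independent in $E_w(\oK)$.}
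\end{equation}

The weight of a word $\fs$ in the alphabet $I$ is the sum of the weights of its letters. Put $F_\emptyset=P_\emptyset=1$. By Proposition \ref{prop:unit} we have $\cT_{w,\bk}=\cP_{w,\bk}+\Delta\cT_{w,\bk}$ for $w\neq0$. By induction on the length we can therefore choose, for each word $\fs$ of length at least $2$, elements $F_\fs\in\cT_\bk$ and $P_\fs\in\cP_\bk$ of the same weight as $\fs$ such that
\begin{equation}\label{eq:rec}
F_\fs=\sum_{\fs=\ft\fu}\tau(F_\ft)\,P_\fu .
\end{equation}
The sum is over all ways of cutting $\fs$ into two possibly empty words. Indeed, \eqref{eq:rec} only prescribes $\Delta F_\fs-P_\fs$ in terms of shorter words. It also holds for words of length at most $1$. We put
\[
\zeta_\phi(\fs)=\ev F_\fs .
\]

\begin{theorem}\label{thm:span}
The space $\cZ_w(\phi)$ is the $K$-span of the products $\ev(h)\,\zeta_\phi(\fs)$ of total weight $w$, where $h\in\cH_{v_0}$ is homogeneous and $\fs$ is a word in $I$. Moreover $\cZ_w(\phi)\cZ_{w'}(\phi)\subset\cZ_{w+w'}(\phi)$.
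\end{theorem}

\begin{proof}
The Kronecker product of two units is a unit, which gives the last assertion. For a word $i_1\cdots i_m$, the upper triangular matrix $(F_{i_{a+1}\cdots i_b})_{0\leq a\leq b\leq m}$ is a unit by \eqref{eq:rec}. So is $\left(\begin{smallmatrix}1&h\\0&1\end{smallmatrix}\right)$ for $h\in\cH$ homogeneous of non-zero weight. Hence the products in the statement belong to $\cZ_w(\phi)$.

Conversely, let $F\in\bG_k(\cT)$ be a unit. We say that a matrix over $\bk$ has type $w$ if its $(a,b)$ entry vanishes unless $k_b-k_a=w$. Let $M=(M_i)_{i\in I}$ be a family of matrices over $\bk$, where the type of $M_i$ is the weight of $i$. Put
\[
\mathbf F(M)=\sum_{\fs=i_1\cdots i_m}F_\fs\,M_{i_1}\cdots M_{i_m}\in\bG_k(\cT_\bk).
\]
This sum is finite, and it is a unit by \eqref{eq:rec}. Let $h\in\bG_k(\cH_\bk)$ and $Q\in\bG_k(\cQ_\bk)$. Since $\tau h=h$ and $\tau Q\in\bG_k(\cP_\bk)$, the matrix
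\[
F'=h\cdot\mathbf F(M)\cdot Q
\]
is also a unit. We claim that $F=F'$ for suitable $h$, $M$ and $Q$.

Call $a+b$ the size of the weight $(a,b)$. Let $s\geq1$, and suppose that $F$ and $F'$ agree in the entries of size less than $s$. Let $D$ be the part of size $s$ of $F-F'$. The part of size $s$ of $\tau(F)^{-1}F-\tau(F')^{-1}F'$ is $\Delta D$, so $\Delta D$ has entries in $\cP_\bk$. By the choice of the $F_i$ we can write
\[
D=h'+\sum_iF_iM_i'+Q',
\]
where $h'$ has entries in $\cH_\bk$, the $M'_i$ have entries in $\bk$, the matrix $Q'$ has entries in $\cQ_\bk$, and all terms have size $s$. Replace $h$, $M_i$ and $Q$ by $h+h'$, $M_i+M_i'$ and $Q+Q'$. The new $F'$ agrees with $F$ in the entries of size at most $s$. The claim follows by induction.

By \eqref{eq:Q}, $\ev Q$ is the identity matrix. Therefore $\ev F=\ev h\cdot\ev\mathbf F(M)$, and the entries of this product have the required form.
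\end{proof}


\section{Difference equations and linear independence}\label{sec:trans}

In this section we work at the place $v_0$ and assume that $\End_{\oK}(\phi)=\bA$.

\subsection{Preliminaries}

We use the following two results.

\begin{theorem}[{\cite[Theorem 3.1.1 and Proposition 3.1.3]{ABP04}}]\label{thm:ABP}
Let $\widetilde\Phi\in\Mat_N(\oK[t])$ have determinant $c(t-\theta)^s$ with $c\neq0$. Let $\psi\in\bT^N$ be a column vector with $\psi^{(-1)}=\widetilde\Phi\psi$. Then $\psi$ is entire. For every row vector $\rho$ over $\oK$ with $\rho\psi(\theta)=0$, there is a row vector $R$ over $\oK[t]$ with $R\psi=0$ and $R(\theta)=\rho$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2.2]{CP12}}]\label{thm:CP}
If $\End_{\oK}(\phi)=\bA$, then the $r^2$ entries of $\Upsilon(\theta)$ are algebraically independent over $\oK$.
\end{theorem}

Theorem \ref{thm:CP} has two consequences. First, the numbers $\ev y_i$ are algebraically independent over $\oK$; recall that $y_0$ is present only if $r\geq2$. Second, the entries of $\Psi$ are algebraically independent over $\oK(t)$, since a relation with coprime coefficients in $\oK[t]$ would specialize to a non-trivial relation at $t=\theta$.

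Let $\bL$ be the fraction field of $\bT$. Its subfield fixed by $\tau$ is $\bk$ \cite[Lemma 3.3.2]{Pap08}. Put
\[
\cK=\oK(t)(\Psi)\subset\bL,\qquad \cV=\cK/\Delta\cK .
\]
The field $\cK$ is stable under $\tau$ and $\sigma$, and $\cV$ is a $\bk$-vector space. We write $[f]$ for the class of $f\in\cK$ in $\cV$. The group $\GL_r(\bk)$ acts on $\cK$ over $\oK(t)$ by $\Psi\mapsto\Psi\gamma$. This action commutes with $\tau$.

\subsection{Independence in depth one}

Let $P\in\cP_{a,b}(\oK)$. When we write $P$ as a polynomial in $y$, its coefficients are homogeneous polynomials of degree $a+rb$ in the entries of $\Psi$, with coefficients in $\oK[t]$. Let $y^\circ$ be the point where $y_0=y_1=1$ and the other $y_i$ vanish. The value of $P$ at $y^\circ$ is
\[
P^\circ=P(\Psi_1,\det\Psi)\in\cK,
\]
where $\Psi_j$ denotes the $j$-th column of $\Psi$. The map $P\mapsto P^\circ$ extends to an embedding of fields $\oK(t)(x,z)\to\cK$ which commutes with $\tau$.

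\begin{proposition}\label{prop:depth1}
The map $\bigoplus_{w\neq0}E_w(\oK)_\bk\to\cV$ given by $P\mapsto[P^\circ]$ is injective.
\end{proposition}

\begin{proof}
Let $\Gamma\subset\GL_r(\bk)$ be the group of matrices $\gamma$ whose first column is $(\alpha(\gamma),0,\dots,0)^{\mathsf T}$. If $P$ has weight $w=(a,b)$, then $\Gamma$ acts on $P^\circ$ by the character $\chi_w=\alpha^a\det^b$. These characters are distinct, so it is enough to treat a single weight $w\neq0$. Suppose that $P\in\cP_w(\oK)$ and $P^\circ=\Delta f$ with $f\in\cK$. We must show that $P$ is torsion in $E_w(\oK)$.

\medskip\noindent\textbf{Step 1.}
Let $\delta$ be the scalar matrix $t$. The element $\delta f-\chi_w(\delta)f$ is killed by $\Delta$, so it lies in $\bk$. Since $\chi_w(\delta)\neq1$, there is exactly one solution of $\Delta f=P^\circ$ with $\delta f=\chi_w(\delta)f$, and we take $f$ to be this solution. As $\delta$ is central, uniqueness gives $\gamma f=\chi_w(\gamma)f$ for all $\gamma\in\Gamma$.

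The field $\bk$ is infinite, so this identity holds for every invertible matrix of the same shape over any extension of $\oK(t)$. The matrices with $\alpha=1$ act transitively on the bases with a given first vector. Hence $f/(\det\Psi)^b$ is a rational function of $\Psi_1$ alone, homogeneous of degree $a$. In other words,
\[
P=\Delta Q,\qquad Q=z^bN/D,
\]
where $N,D\in\oK(t)[x]$ are homogeneous and coprime, and $\deg N-\deg D=a$ if $N\neq0$.

\medskip\noindent\textbf{Step 2.}
We show that $D$ does not involve $x$. This is clear if $r=1$, so let $r\geq2$. The map $\tau$ is an automorphism of $\oK(t)[x]$, and $Q-\tau Q$ is a polynomial in $x$ and $z$. Therefore $\tau D=cD$ with $c\in\oK(t)^\times$. It follows that $D(\Psi_1)/D(\Psi_2)$ is fixed by $\tau$, so it lies in $\bk$. The entries of $\Psi_1$ and $\Psi_2$ are algebraically independent over $\oK(t)$. Hence $D\in\oK(t)$.

\medskip\noindent\textbf{Step 3.}
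Put $Q'=\tau Q\in\oK(t)[x,z]$, so that $Q'=\sigma Q'-P$. Let $S$ be the finite set of poles of the coefficients of $Q'$. The matrix $\Phi$ has polynomial entries, so the poles of $\sigma Q'$ are $q$-th roots of elements of $S$. Thus $S$ is stable under $s\mapsto s^q$, and its elements are algebraic over $\Fq$. Hence $cQ'\in\cP_w(\oK)$ for some non-zero $c\in\bA$. By \eqref{eq:Q} we get $cQ\in\cQ_w(\oK)$, and $cP=\Delta(cQ)$ vanishes in $E_w(\oK)$.
\end{proof}

\subsection{Symbols}

Put $\bL_{-1}=0$, and define inductively for $m\geq0$
\[
\bL_m'=\{f\in\bL:\ \Delta f\in\bL_{m-1}\},\qquad \bL_m=\text{the $\cK$-span of }\bL_m' .
\]
Thus $\bL'_0=\bk$ and $\bL_0=\cK$. By induction, all these spaces are stable under $\tau$, and $\bL_{m-1}\subset\bL_m'$. The tensor products below are over $\bk$. Let
\[
\kappa:\cK\otimes\cV^{\otimes(m-1)}\to\cV^{\otimes m},\qquad \kappa(f\otimes u)=u\otimes[f].
\]

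\begin{lemma}\label{lem:symbol}
There are $\cK$-linear maps $\sym_m:\bL_m\to\cK\otimes\cV^{\otimes m}$ which vanish on $\bL_{m-1}$ and satisfy $\sym_m\circ\,\tau=(\tau\otimes1)\circ\sym_m$, such that $\sym_0$ is the identity and
\[
\sym_m(f)=1\otimes\kappa\big(\sym_{m-1}(\Delta f)\big)\qquad\text{for $m\geq1$ and }f\in\bL_m' .
\]
\end{lemma}

\begin{proof}
Suppose that $\sym_{m-1}$ has been constructed. The map $f\mapsto\kappa(\sym_{m-1}(\Delta f))$ on $\bL_m'$ is $\bk$-linear. It vanishes on $\bL_{m-1}$, because $\sym_{m-1}\circ\,\Delta=(\Delta\otimes1)\circ\sym_{m-1}$ there and $\kappa\circ(\Delta\otimes1)=0$.

It remains to see that the surjection $\cK\otimes(\bL'_m/\bL_{m-1})\to\bL_m/\bL_{m-1}$ is injective. The elements of $\bL'_m/\bL_{m-1}$ are fixed by $\tau$. Take a shortest non-trivial $\cK$-linear relation between $\bk$-linearly independent ones, and normalize one coefficient to $1$. Applying $\Delta$ gives a shorter relation. So all the coefficients are fixed by $\tau$ and lie in $\bk$, which is a contradiction.
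\end{proof}

\subsection{A result for linear independence}

\begin{theorem}\label{thm:indep}
Let $I$ be an alphabet whose letters have non-zero weights. For each word $\fs$ let $P_\fs\in\cP(\oK)_\bk$ and $F_\fs\in\bT[x,z]_\bk$ have the weight of $\fs$, with $P_\emptyset=F_\emptyset=1$. Suppose that \eqref{eq:rec} holds, and that for each $w$ the $P_i$ with $i\in I$ of weight $w$ are linearly independent in $E_w(\oK)_\bk$. Then the numbers $\ev F_\fs$ are linearly independent over $\oK(\Psi(\theta))$.
\end{theorem}

\begin{proof}
These numbers are defined by Lemma \ref{lem:conv} and induction on the length. Suppose that
\begin{equation}\label{eq:relation}
\sum_\fs a_\fs(\Psi(\theta))\,\ev F_\fs=0
\end{equation}
is a non-trivial finite relation, where the $a_\fs$ are polynomials over $\oK$. We may assume that $I$ is finite. Let $m$ be the greatest length of a word with $a_\fs(\Psi(\theta))\neq0$. From now on we only consider words of length at most $m$. After multiplying $P_\fs$ and $F_\fs$ by $c^{\,\mathrm{length}(\fs)}$ for a suitable non-zero $c\in\bA$, we may assume that they have no denominators.

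\medskip\noindent\textbf{Step 1.} We lift the relation to functions of $t$.
Write $F_\fs=\sum_\nu F_{\fs,\nu}y^\nu$ with $F_{\fs,\nu}\in\bT$. Let $y^*$ be the value of $y$ at $x=(1,0,\dots,0)$ and $z=1$. Its coordinates are $\det\Upsilon$ and the entries of the first column of $\Upsilon$. They belong to $\oK[\Psi,1/\det\Psi]$, and $y^*(\theta)=\ev y$. Multiplying the $a_\fs$ by a power of the determinant, we may assume that
\[
f=\sum_{\fs,\nu}a_\fs(\Psi)\,(y^*)^\nu F_{\fs,\nu}
\]
is a $\oK$-linear combination of functions $\lambda(\Psi)F_{\fs,\nu}$, where $\lambda$ is a monomial. By \eqref{eq:relation} we have $f(\theta)=0$.

For $\fs$ of weight $(a,b)$ put $d(\fs)=a+rb$. Fix a large integer $d$, and let $\psi$ be the column of all the functions $\lambda(\Psi)F_{\fs,\nu}$ with $\deg\lambda+d(\fs)\leq d$. Then $f=\rho\psi$ for a row vector $\rho$ over $\oK$. Applying $\sigma$ to \eqref{eq:rec} gives
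\[
\sigma F_\fs=F_\fs+\sum_{\fs=\ft\fu,\ \fu\neq\emptyset}F_\ft\;\sigma P_\fu .
\]
The coefficients of $\sigma P_\fu$ in the variables $y$ are homogeneous of degree $d(\fu)$ in $\Psi$ over $\oK[t]$. Hence $\psi^{(-1)}=\widetilde\Phi\psi$, where $\widetilde\Phi$ has entries in $\oK[t]$ and is block triangular with respect to the length of $\fs$. Its diagonal blocks describe the substitution $\Psi\mapsto\Phi\Psi$ on homogeneous polynomials. So $\det\widetilde\Phi$ is a power of $\det\Phi$. By Theorem \ref{thm:ABP} we have $f=(\rho-R)\psi$ with $R(\theta)=\rho$, that is,
\begin{equation}\label{eq:lift}
f=(t-\theta)\sum_{\fs,\nu}b_{\fs,\nu}F_{\fs,\nu},\qquad b_{\fs,\nu}\in\oK[t][\Psi].
\end{equation}

\medskip\noindent\textbf{Step 2.} We take symbols.
We apply $[\,\cdot\,]$ and $\sym_l$ to polynomials in $y$ coefficient by coefficient. Let $\fs=i_1\cdots i_l$. By \eqref{eq:rec}, $\Delta F_\fs$ is the sum of $\tau(F_{i_1\cdots i_{l-1}})P_{i_l}$ and of terms involving $F_\ft$ for shorter words $\ft$. By induction and Lemma \ref{lem:symbol}, we get $F_\fs\in\bL_l'[y]$ and
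\[
\sym_l(F_\fs)=1\otimes[P_{i_1}]\otimes\dots\otimes[P_{i_l}].
\]
By Proposition \ref{prop:depth1} there are $\bk$-linear forms $\pi_j$ on $\cV$, for $j\in I$, with $\pi_j[P_i^\circ]=\delta_{ij}$. Put
\[
\Pi_{ij}(y)=\pi_j[P_i]\in\bk[y].
\]
The matrix $\Pi(y^\circ)$ is the identity, so $\det\Pi$ is a non-zero element of $\bk[y]$.

Fix a word $j_1\cdots j_m$. Apply $\sym_m$ and then $1\otimes\pi_{j_1}\otimes\dots\otimes\pi_{j_m}$ to \eqref{eq:lift}. The words of length less than $m$ disappear, and we obtain
\[
\sum_{\fs=i_1\cdots i_m}a_\fs(\Psi)\,\Pi_{i_1j_1}(y^*)\cdots\Pi_{i_mj_m}(y^*)\ \in\ (t-\theta)\,\oK[t][\Psi]_\bk .
\]

\medskip\noindent\textbf{Step 3.} We specialize at $t=\theta$.
Let $\Pi_\theta$ be the value of $\Pi$ at $t=\theta$ and $y=\ev y$. The last formula shows that the row vector $(a_\fs(\Psi(\theta)))$, indexed by the words of length $m$, is killed by $\Pi_\theta^{\otimes m}$. The numbers $\ev y_i$ are algebraically independent over $K$, so $\det\Pi_\theta\neq0$. Hence this row vector is zero, which contradicts the choice of $m$.
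\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{sec:proofA}

Let $h$ run through a homogeneous $\bk$-basis of $\cH_{v_0,\bk}\subset\bk[y]$. Since the $\ev y_i$ are algebraically independent, the numbers $\ev h$ are linearly independent over $\oK$. They lie in $\oK(\Psi(\theta))$. By \eqref{eq:indep} and Theorem \ref{thm:indep}, the $\zeta_\phi(\fs)$ are linearly independent over this field. So the products $\ev(h)\zeta_\phi(\fs)$, of all weights together, are linearly independent over $\oK$.

By Theorem \ref{thm:span}, those of weight $w$ form a $K$-basis of $\cZ_w(\phi)$. They are counted by the series
\[
\frac{H_{v_0}(X,Y)}{1-\sum_{(a,b)\neq0}\ell_{a,b}X^aY^b},
\]
and \eqref{eq:ell} finishes the proof. \qed


\section{Applications to multiple polylogarithms of Drinfeld modules}\label{sec:app}

\subsection{Convergent series}\label{sec:small}

A homogeneous element $P\in\cP(\oK)$ of non-zero weight is called \emph{small} if its coefficients in the variables $y$, at the place $v_0$, have Gauss norm less than $1$. For instance, $\xi x_0^s$ is small when $|\xi|$ is small enough.

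If $f=\sum c_jt^j$ is entire and $\|f\|<1$, then $|c_j|\leq c\rho^{-j}$ for some $c<1<\rho$. Hence $f^{(d)}$ tends to $0$ uniformly on the disc $|t|\leq|\theta|$. So for small $P_1,\dots,P_m$ the series
\[
F(P_1,\dots,P_m)=\sum_{d_1>\dots>d_m\geq0}\tau^{d_1}(P_1)\cdots\tau^{d_m}(P_m)
\]
converges in $\bO[y]$, and its image under $\ev$ is \eqref{eq:Li}. Separating the terms with $d_m=0$ gives
\begin{equation}\label{eq:tele}
\Delta F(P_1,\dots,P_m)=\tau\big(F(P_1,\dots,P_{m-1})\big)\,P_m .
\end{equation}
This is \eqref{eq:rec} with $P_\fs=0$ for all words of length at least $2$.

\subsection{Proof of Theorem \ref{thm:C}}

By \eqref{eq:tele} and Theorem \ref{thm:indep}, (1) implies (2). Conversely, suppose that $\sum c_iP_i=\Delta Q$ with $Q\in\cQ_w(\oK)$ and with $c_i\in\bA$ not all zero. Then $\sum c_iF(P_i)-Q$ is fixed by $\tau$, so it lies in $\bA[y]$. By \eqref{eq:Q}, the number $\sum c_i(\theta)\Li_\phi(P_i)$ belongs to $\oK(\Psi(\theta))$, and (2) fails. \qed

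\begin{corollary}
Suppose that $\End_{\oK}(\phi)=\bA$. Each of the following families is linearly independent over the field of periods and quasi-periods of $\phi$.
\begin{enumerate}
\item The iterated logarithms $\Li_\phi(\xi_{i_1}x_0,\dots,\xi_{i_m}x_0)$, where $\xi_1,\dots,\xi_l\in\phi(\oK)$ are $\bA$-linearly independent and the $\xi_ix_0$ are small.
\item The values $\Li_\phi((\xi x_0)^{s_1},\dots,(\xi x_0)^{s_m})$ for all tuples of positive integers. Here $\xi\in\oK$ is such that $\xi x_0$ is small, and $\xi\notin R$ for some valuation ring $R\supset O$ of $\oK$ in which $g_r$ is invertible.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Theorem \ref{thm:C}, since $E_{1,0}=\phi$. For (2) we must show that $P=(\xi x_0)^s$ is not torsion in $E_w(\oK)$, where $w=(s,0)$. Suppose that $cP=\Delta Q$ with $c\in\bA$ monic. Write $Q=Q_0+cQ_1$, where the coordinates of $Q_0$ in the basis $(t-\theta)^{o(\mu)}\mu$ have degree in $t$ less than $\deg c$.

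The map $\tau$ sends this basis to a basis of $R[x]_w$. So $\tau Q_0$ has degree in $t$ less than $\deg c$, and $\|\tau Q_0\|=\|Q_0\|^q$ for the Gauss norm attached to $R$. Since $c$ divides $\Delta Q_0$, the polynomial $\tau Q_0$ is the remainder of $Q_0$ modulo $c$. Thus $\|Q_0\|^q\leq\|Q_0\|$, and $Q_0\in\cQ_w(R)$. The class of $P$ is that of $\Delta Q_0/c\in\cP_w(R)$. As $P\in\cC_w(\oK)$, Lemma \ref{lem:normal} gives $P\in\cC_w(R)$. This contradicts $\xi\notin R$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

We keep the hypotheses of the theorem. There is a single place above $\infty$, and $L_{v_0}=\mathbb F_{q^n}((1/\theta))$.

\subsubsection{Endomorphisms}
Let $M=\oK\{\tau\}$ be the $t$-motive of $\phi$, on which $t$ acts by right multiplication by $\phi_t$. It has the $\oK[t]$-basis $1,\tau,\dots,\tau^{r-1}$, and
\begin{equation}\label{eq:motive}
(t-\theta)\cdot1=g_1\tau+\dots+g_r\tau^r .
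\end{equation}
For each place of $\oK$ we put a weighted Gauss norm on $M$. At a finite place we take $\|\tau^j\|=1$, and at an infinite place we take $\|\tau^j\|=|\theta|^{q^j/(q^r-1)}$, for $0\leq j<r$. In both cases \eqref{eq:motive} gives $\|\tau u\|=\|u\|^q$ for all $u\in M$.

Let $f\in\End_{\oK}(\phi)$. Right multiplication by $f$ is $\oK[t]$-linear, hence bounded by some constant $c$, and it commutes with $\tau$. So $\|uf\|^{q^d}\leq c\|u\|^{q^d}$ for all $d$, and $\|uf\|\leq\|u\|$. Take $u=1$ and write $f=\sum_{j<r}b_j(t)\cdot\tau^j$ in $M$. The coefficients of $b_j$ have absolute value at most $1$ at all places, and less than $1$ at the infinite places if $j\geq1$. By the product formula, $b_j=0$ for $j\geq1$.

Therefore $f$ multiplies $\tau^i$ by $b_0^{(i)}$. The elements $\tau,\dots,\tau^r$ are linearly independent over $\oK[t]$, so \eqref{eq:motive} gives $b_0^{(i)}=b_0$ whenever $g_i\neq0$. By the condition on the greatest common divisor, $b_0\in\bA$. Thus $\End_{\oK}(\phi)=\bA$.

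\subsubsection{A norm}
Put on $\bT[x,z]$ the weighted Gauss norm with
\[
\|\theta x_0\|=|\theta|^{-\frac1{q^r-1}},\qquad \|x_j\|=|\theta|^{-\frac{q^j}{q^r-1}}\quad(0<j<r),\qquad \|\theta z\|=|\theta|^{-\frac1{q-1}} .
\]
By \eqref{eq:tau}, up to terms of smaller norm, $\tau$ acts by
\begin{equation}\label{eq:cycle}
-\theta x_0\mapsto x_1\mapsto\dots\mapsto x_{r-1}\mapsto g_rx_0,\qquad -\theta z\mapsto(-1)^{r-1}g_rz .
\end{equation}
Hence $\|\tau F\|=\|F\|^q$ for all $F$. The Gauss norm in the variables $y$ has the same property, and the two norms are equivalent in each weight. So they are equal. We have $\|x_0\|<|\theta|^{-1}$, $\|z\|<|\theta|^{-1}$ and $\|x_j\|<1$. It follows that all elements of $\cM$ are small.

\subsubsection{Proof of (1) and (2)}
There are $ne_w$ monomials $P\in\cM$ of weight $w\neq0$, and each $F(P)$ defines an element of $U_w$. We claim that these elements are linearly independent.

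Suppose that $\sum c_PF(P)=Q\in\cQ_w$ with $c_P\in\bA$. Then $\|Q\|<1$ and $\sum c_PP=Q-\tau Q$. If $Q\neq0$, then $\|\tau Q\|<\|Q\|$, so $Q$ and $\sum c_PP$ have the same terms $\theta^j\mu$ of maximal norm, with coefficients in $\mathbb F_{q^n}[t]$. But such terms satisfy $j\geq o(\mu)$ for $Q$, and $j<o(\mu)$ for $\sum c_PP$. Hence $Q=0$, and all $c_P$ vanish.

By Proposition \ref{prop:unit}, the $F(P)$ form a basis of $U_{w,\bk}$. After removing $h_w$ of them we get a basis of $(U_w/\cH_w)_\bk$, and this defines $\cM'$. In \S\ref{sec:gen} we may take $I=\cM'$, and by \eqref{eq:tele} we may take for the $F_\fs$ the series $F(P_1,\dots,P_m)$. The basis found in \S\ref{sec:proofA} is then the one in (2).

For any $P_1,\dots,P_m\in\cM$, the matrix $(F(P_{a+1},\dots,P_b))_{0\leq a\leq b\leq m}$ is a unit. So the series in (1) belong to $\cZ_w(\phi)$. If $h\in\cH_w$ with $w\neq0$, then $h$ is a $\bk$-linear combination of the $F(P)$ modulo $\cQ_{w,\bk}$. Thus $\ev h$ is a $K$-linear combination of the $\Li_\phi(P)$ with $P\in\cM$. Finally, the $\Fq$-span of $\cM$ is closed under multiplication. By the stuffle product of the sums \eqref{eq:Li}, the span of the series in (1), over all weights, is closed under multiplication. So (1) follows from (2).

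\subsubsection{Proof of (3)}
Let $w=(a,b)$. Let $\overline{\cT}_w$ be the quotient of the closed unit ball of $\cT_w$ by the open unit ball. A non-zero element of $\cH_w$ has norm $1$. Conversely, if the class of $F$ in $\overline{\cT}_w$ is fixed by $\tau$, then $\tau^dF$ converges to an element of $\cH_w$ with the same class. Thus $\cH_w$ is isomorphic to the fixed part of $\overline{\cT}_w$.

The module $\overline{\cT}_w$ is free over $\mathbb F_{q^n}[t]$ on the monomials
\[
\mu_{\mathbf a}=\theta^{j}(-\theta x_0)^{a_0}x_1^{a_1}\cdots x_{r-1}^{a_{r-1}}(-\theta z)^b,\qquad j=\frac{\sum_i(a_i+b)q^i}{q^r-1}\in\mathbb Z,
\]
where $\mathbf a=(a_0,\dots,a_{r-1})$ has sum $a$. By \eqref{eq:cycle},
\[
\tau\mu_{\mathbf a}=(-1)^{(r-1)b}(-g_r)^{a_{r-1}+b}\,\mu_{\mathbf a'},\qquad \mathbf a'=(a_{r-1},a_0,\dots,a_{r-2}).
\]
Suppose that the orbit of $\mathbf a$ has length $m$. Then $q^m-1$ divides $\sum_{i<m}(a_i+b)q^i$, so $q-1$ divides $\sum_{i<m}(a_i+b)$. It follows that $\tau^m\mu_{\mathbf a}=(-1)^{(r-1)bm}\mu_{\mathbf a}$. A fixed element supported on this orbit is determined by its coefficient $c\in\mathbb F_{q^n}[t]$ of $\mu_{\mathbf a}$, and the only condition on $c$ is $c^{(m)}=(-1)^{(r-1)bm}c$. This proves (3). \qed


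\end{document}
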